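\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\im}{{\rm Im}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\qi}{{\mathbf i}}
\newcommand{\qj}{{\mathbf j}}
\newcommand{\qk}{{\mathbf k}}

\begin{document}

\title[Reflection groups and Weil classes on abelian eightfolds]
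{Twisted reflection groups and Weil classes on abelian eightfolds with multiplication by a biquadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be one of the biquadratic CM-fields $\QQ(\sqrt2,\sqrt{-1})$, $\QQ(\sqrt3,\sqrt{-1})$, $\QQ(\sqrt5,\sqrt{-1})$, $\QQ(\sqrt5,\sqrt{-3})$. Polarized abelian eightfolds of split Weil type for $K$ have an $8$-dimensional moduli space. Markman proved that their Weil classes are algebraic, provided a class $\kappa(E)$, built from two secant sheaves on an abelian fourfold, stays algebraic under deformation.

We prove unconditionally that the Weil classes and $\kappa(E)$ are algebraic along a hypersurface in the moduli space. Its very general member has the largest possible Mumford--Tate group, and all powers of that member satisfy the Hodge conjecture. The Hecke translates of the hypersurface meet every curve in the moduli space in a dense set. The hypersurface is swept out by Prym varieties of coverings of $\PP^1$ whose monodromy lies in $W(E_8)$ or $W(H_4)$, twisted by a root of unity. The very general point of the moduli space remains open.
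\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{An outline of the construction}
\label{sec-outline}
Let $K$ be a CM-field of degree $e$, with maximal totally real subfield $F$. Consider a complex abelian variety $A$ with an embedding $\eta:K\to\End_\QQ(A)$, and put $d:=\dim_KH^1(A,\QQ)$. Each embedding $\sigma:K\to\CC$ has a $d$-dimensional eigenspace $H^1_\sigma(A)\subset H^1(A,\CC)$. The pair $(A,\eta)$ is of \emph{Weil type} if $\dim H^{1,0}_\sigma(A)=d/2$ for all $\sigma$. In that case $\oplus_\sigma\wedge^dH^1_\sigma(A)$ is the complexification of a space $HW(A,\eta)$ of rational Hodge classes, the \emph{Weil classes} \cite[Sec. 4]{DM}. We only use polarizations whose Rosati involution restricts to complex conjugation on $K$. A polarized pair is of \emph{split} type if $H^1(A,\QQ)$ contains an isotropic $K$-subspace of dimension $d/2$.

For $e=2$, Markman proved that the Weil classes are algebraic on all fourfolds and on split sixfolds \cite{M1}, following work of Schoen and Koike for $\QQ(\sqrt{-3})$ and $\QQ(\sqrt{-1})$ \cite{S1,S2,Ko}. For arbitrary $K$, they are algebraic at the CM points of the moduli spaces, by the recent proof of the Hodge conjecture for CM abelian varieties \cite{OAI,Mi}. That result is not used below.

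For families with $e>2$, Markman obtained a conditional statement. He attaches an object $E\in D^b(X\times\hat X)$ to two secant sheaves on an abelian variety $X$ with real multiplication by $F$. Under a genericity assumption on the sheaves, he shows that the normalized Chern character $\kappa(E)$ stays of Hodge type on all deformations $(A,\eta)$ of $X\times\hat X$ of Weil type, and that $HW(A,\eta)$ is algebraic \emph{if} $\kappa(E)$ stays algebraic on $A$ \cite[Theorem 1.1.2]{M2}. His examples of such sheaves have $e=d=4$ and $K$ biquadratic \cite[Sec. 11.2.1]{M2}. This is the case we treat.

Assume from now on that $e=d=4$, so that $\dim A=8$. Up to isometry there is a unique $4$-dimensional $K$-vector space $V_0$ with a compatible symplectic form $\psi_0:V_0\times V_0\to\QQ$ of split type. Let $\GG$ be its special unitary group, regarded as an algebraic group over $\QQ$. Then $\GG(\RR)\cong SU(2,2)\times SU(2,2)$. The $K$-linear Hodge structures of type $\{(1,0),(0,1)\}$ on $V_0$ which are polarized by $\psi_0$ form the symmetric domain $\Omega=D_1\times D_2$ of $\GG(\RR)$, and all of them are of Weil type. Fix a neat congruence subgroup $\Gamma\subset\GG(\QQ)$ and set
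\[
\M:=\Gamma\backslash\Omega .
\]
This is a smooth $8$-dimensional quasi-projective variety. It carries an abelian scheme, among whose fibers every eightfold of split Weil type for $K$ occurs up to isogeny. If $Z\subset\M$ has inverse image $\tilde Z\subset\Omega$, then the \emph{Hecke translates} of $Z$ are the images in $\M$ of the sets $g\tilde Z$, $g\in\GG(\QQ)$.

The largest families in $\M$ with algebraic Weil classes that we have found in the literature are $6$-dimensional. One consists of the products $X\times\hat X$ themselves, on which the Weil classes are polynomials in divisor classes. If $K$ is cyclotomic there is also Schoen's family of Prym varieties of \'etale cyclic coverings of curves of genus $3$, which has at most $6$ moduli \cite{S1}.

We use non-abelian coverings of $\PP^1$ instead. Let $R$ be the reflection representation of $W(E_8)$ or $W(H_4)$. Choose an element $w$ of the group, with an eigenvalue $\zeta$, which makes $R$ into a $2$-dimensional $K$-vector space, and choose four reflections $r_0,\dots,r_3$. Consider the coverings with ten branch points and local monodromies
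\[
r_0,\ r_0,\ r_1,\ r_1,\ r_2,\ r_2,\ r_3,\ r_3,\ \zeta^{-1}w,\ \zeta w^{-1}.
\]
They depend on $7$ parameters. The twist by $\zeta$ gives their Prym varieties an action of $K$, and these are eightfolds of split Weil type. Their Weil classes are algebraic, by Schoen's theorem and Brauer induction. The main point is to choose the reflections so that the Prym varieties really have $7$ moduli. We do this for four fields.

\begin{thm}
\label{thm-main}
{\rm (Corollary \ref{cor-roots}, Proposition \ref{prop-hypersurface}, and Section \ref{sec-examples}).}
Let $K$ be one of the fields
\[
\QQ(\sqrt2,\sqrt{-1}),\quad \QQ(\sqrt3,\sqrt{-1}),\quad \QQ(\sqrt5,\sqrt{-1}),\quad \QQ(\sqrt5,\sqrt{-3}).
\]
There is an irreducible closed algebraic hypersurface $Z\subset\M$ with the following properties.
\begin{enumerate}
\item
\label{item-algebraic}
At every point of $Z$, and of its Hecke translates, all Weil classes are algebraic. So is the flat deformation of the class $\kappa(E)$ of \cite[Theorem 1.1.2]{M2}.
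\item
\label{item-generic}
The very general member $A$ of $Z$ has special Mumford--Tate group $\GG$. No non-zero Weil class on $A$ is a polynomial in divisor classes, and the Hodge conjecture holds for $A^n$, for all $n\geq1$.
\item
\label{item-dense}
Let $S\subset\M$ be an irreducible subvariety of positive dimension. The union of the Hecke translates of $Z$ meets $S$ in a subset which is dense in the classical topology.
\end{enumerate}
\end{thm}

The statement one wants is the algebraicity of the Weil classes on all of $\M$, and ultimately for all $K$ and $d$. We do not prove it. For the four fields above, Theorem \ref{thm-main} falls short by one dimension (see Remark \ref{rem-limit}).

Two ingredients come from earlier work. The cycles are ultimately Schoen's \cite{S1}. They were applied to quaternionic coverings in \cite{vGV} and to abelian coverings in \cite{PZ}. Our reduction to the cyclic case imitates the use of Brauer's theorem for the constants of Artin $L$-functions \cite{De}. The method for computing the rank of the period map is due to Alexeev, Donagi, Farkas, Izadi, and Ortega \cite{ADFIO}. They proved that $W(E_6)$-coverings dominate the moduli space of principally polarized abelian sixfolds by checking that the monodromy forms of a totally degenerate covering are linearly independent.

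\subsection{Organization of the paper}
Section \ref{sec-notation} lists the notation. In Section \ref{sec-prym} we define the Prym variety attached to a representation of a finite group, and show that its Weil classes are algebraic if the branch points come in inverse pairs. In Section \ref{sec-period} we reduce the existence of $Z$ to the linear independence of seven hermitian forms in two variables. In Section \ref{sec-hypersurfaces} we show that every irreducible hypersurface with algebraic Weil classes has the three properties in Theorem \ref{thm-main}. In Section \ref{sec-examples} we exhibit the reflections and compute the seven forms for each of the four fields.

\section{Notation}
\label{sec-notation}
A class in complex cohomology is called \emph{algebraic} if it is a complex linear combination of classes of subvarieties. For a rational class this agrees with the usual notion. For $x\in K$ we write $|x|^2:=x\bar x$ and $\tr(x):=x+\bar x$. Both are elements of $F$.

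\medskip
\begin{center}
\begin{tabular}{lll}
$\GG$, $\Omega$, $\M$ & the group, period domain, and moduli space & Sec. \ref{sec-outline}\\
$G$, $Y$ & a finite group and a curve on which it acts & Sec. \ref{sec-prym-def}\\
$M$, $h$ & a representation of $G$ and its hermitian form & Sec. \ref{sec-prym-def}\\
$V(Y,M)$ & $\Hom_G(H_1(Y,\QQ),M)$ & Sec. \ref{sec-prym-def}\\
$A(Y,M)$ & the abelian variety with $H^1=V(Y,M)$ & Sec. \ref{sec-prym-def}\\
$U$ & a space of linear relations in $M$ & (\ref{eq-U})\\
$q_I$ & a hermitian form on $U$ & (\ref{eq-q})\\
$R$, $\alpha_j$ & a reflection representation and four roots & Def. \ref{def-quadruple}\\
$b_j$ & a hermitian form on $U$ & (\ref{eq-seven})\\
$[a,b;c]$ & $a|y|^2+b|z|^2+\tr(cz\bar y)$ & Sec. \ref{sec-forms}
\end{tabular}
\end{center}

\section{Weil classes on Prym varieties of Galois coverings}
\label{sec-prym}

\subsection{The Prym variety of a representation}
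\label{sec-prym-def}
Let a finite group $G$ act faithfully on a smooth connected projective curve $Y$. Given a finite dimensional representation $M$ of $G$, over $K$ or over $\CC$, set
\[
V(Y,M):=\Hom_G(H_1(Y,\QQ),M)=(H^1(Y,\QQ)\otimes_\QQ M)^G .
\]
Suppose that $M$ is a representation over $K$, and choose a $G$-invariant totally positive definite hermitian form $h$ on it. Then $V(Y,M)$ is a rational Hodge structure of weight one with an action of $K$. The tensor product of the cup product with $\tr_{K/\QQ}\circ h$ restricts to a compatible polarization $\psi$. Hence $V(Y,M)$ is the first cohomology of an abelian variety $A(Y,M)$ with multiplication by $K$, well defined up to isogeny.

An \emph{admissible $G$-curve} is a connected nodal projective curve $Y_0$ with a $G$-action satisfying three conditions. The action is free on a dense open subset. The stabilizer of each node preserves both branches and acts on their tangent lines by inverse characters. The quotient $C_0:=Y_0/G$, marked by the branch points in its smooth locus, is stable. We use the following standard description of the deformations of such curves.

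\begin{thm}
\label{thm-acv}
{\rm (\cite[Sec. 3 and 4]{ACV}).}
Suppose that $C_0$ has arithmetic genus $p$ and $b$ marked points. Then $Y_0$ is the fiber at a point $0$ of a family of admissible $G$-curves over a smooth irreducible variety $B$ of dimension $3p-3+b$. There are functions $t_\nu$, indexed by the nodes $\nu$ of $C_0$, which are part of a system of local coordinates at $0$, such that the family has local equation $xy=t_\nu$ at each node over $\nu$. The marked points and their local monodromies extend over $B$, after an \'etale base change, and a smooth fiber has no other branch points.
\end{thm}

\subsection{Coverings with paired branch points}

\begin{thm}
\label{thm-schoen}
{\rm (Schoen \cite{S1}; see also \cite[Theorem 1.2]{PZ}).}
Let $Y\to C$ be a connected \'etale cyclic covering of degree $m\geq3$ of a curve of genus $p\geq2$, and let $\chi$ be a faithful character of its Galois group. Then the line $\wedge^{2p-2}V(Y,\chi)$ in $H^{2p-2}(J(Y),\CC)$ is spanned by an algebraic class.
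\end{thm}

We say that the action of $G$ on $Y$ is \emph{paired} if the set of points with non-trivial stabilizer admits a $G$-equivariant involution $y\mapsto y^*$, such that $y^*\notin Gy$ and the common stabilizer of $y$ and $y^*$ acts on $T_yY$ and $T_{y^*}Y$ by inverse characters. This property is locally constant in families. It is inherited by the action of a subgroup. It is also inherited by the action of $G/N$ on $Y/N$, for a normal subgroup $N$, since the tangent line to $Y/N$ at the image of $y$ is the $|N_y|$-th tensor power of $T_yY$.

\begin{lem}
\label{lem-cyclic}
Let a cyclic group of order $m$ have a faithful paired action on $Y$, and let $\chi$ be a faithful character. Then the line $\wedge^{top}V(Y,\chi)$ in $H^*(J(Y),\CC)$ is spanned by an algebraic class.
\end{lem}

\begin{proof}
If $m\leq2$, then $V(Y,\chi)$ is the first cohomology of a quotient of $J(Y)$, and the line is spanned by the pullback of the class of a point.

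Let $m\geq3$. Suppose that the quotient curve has genus $g$ and that there are $b$ branch points. Put $p:=g+b/2$. Then $\dim V(Y,\chi)=2g-2+b=2p-2$, so we may assume that $p\geq2$. Glue $y$ to $y^*$, for every ramification point $y$. We get an admissible curve $Y_0$, whose quotient is irreducible of arithmetic genus $p$ and has no marked points. By Theorem \ref{thm-acv}, $Y_0$ is the special fiber of a family over a smooth pointed curve $(T,0)$, whose other fibers $Y_t$ are \'etale cyclic coverings of smooth curves of genus $p$.

Call \emph{primitive part} of a rational representation of the cyclic group the summand whose complexification is the sum of the faithful characters in it. Every node of $Y_0$ has a non-trivial stabilizer, which preserves the branches. Hence neither the span of the vanishing cycles nor the first cohomology of the dual graph has a primitive part. It follows that the primitive part of $H^1(Y_t,\QQ)$ extends across $0$ as a polarized variation of Hodge structure, whose fiber at $0$ is the primitive part of $H^1(Y,\QQ)$.

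Consider the corresponding abelian scheme over $T$. The lines $\wedge^{2p-2}V(Y_t,\chi)$ form a local subsystem of its cohomology, with fiber $\wedge^{2p-2}V(Y,\chi)$ at $0$. They are algebraic for $t\neq0$, by Theorem \ref{thm-schoen}. The locus where a flat class is algebraic is a countable union of closed algebraic subsets, by the properness of the components of the relative Hilbert scheme. Hence the line at $t=0$ is algebraic as well.
\end{proof}

\begin{prop}
\label{prop-paired}
If the action of $G$ on $Y$ is paired, then for every representation $M$ of $G$ over $K$ the Weil classes of $A(Y,M)$ are algebraic.
\end{prop}

\begin{proof}
Set $J:=J(Y)$. Let $L$ be a complex representation of $G$ of dimension $r$. A basis of $L$ embeds $V(Y,L)$ in $H^1(Y,\CC)\otimes\CC^r=H^1(J^r,\CC)$. Call $L$ \emph{good} if the line $\wedge^{top}V(Y,L)\subset H^*(J^r,\CC)$ is spanned by an algebraic class. This does not depend on the basis. Indeed, $GL_r(\QQ)$ acts on $J^r$ by quasi-isogenies and so preserves the space of algebraic classes, and hence so does its Zariski closure $GL_r(\CC)$.

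\underline{Step 1:} If two of $L$, $L'$, $L\oplus L'$ are good, then so is the third. Let $a$ and $a'$ span the lines of $L$ and $L'$. The line of $L\oplus L'$ is spanned by $a\boxtimes a'$, which is algebraic if $a$ and $a'$ are. Suppose that $a$ and $a\boxtimes a'$ are algebraic. Numerical and homological equivalence agree on complex abelian varieties \cite{Li}, so there is an algebraic class $c$ with $\int a\cup c=1$. Then $a'=\pm pr_{2*}((a\boxtimes a')\cup pr_1^*c)$ is algebraic.

\underline{Step 2:} Let $\chi$ be a one-dimensional character of a subgroup $H$. We show that $L:=\Ind_H^G\chi$ is good. Realize $L$ as the space of functions $f:G\to\CC$ with $f(\gamma g)=\chi(\gamma)f(g)$ for $\gamma\in H$. Use as coordinates the values at representatives $\gamma_1,\dots,\gamma_r$ of $H\backslash G$. Frobenius reciprocity gives
\[
V(Y,L)=\{(\gamma_1^*v,\dots,\gamma_r^*v)\ :\ v\in\Hom_H(H_1(Y,\QQ),\chi)\}.
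\]
Put $Y':=Y/\ker\chi$. The cyclic group $H/\ker\chi$ has a faithful paired action on $Y'$. The space displayed above is the isomorphic image of $V(Y',\chi)$ under pullback by the composition of
\[
J^r\to J,\qquad (x_1,\dots,x_r)\mapsto\sum_j\gamma_jx_j,
\]
with the norm map $J\to J(Y')$. So $L$ is good, by Lemma \ref{lem-cyclic}.

\underline{Step 3:} Let $L$ be arbitrary. By Brauer's theorem \cite[Sec. 10.5]{Se}, we have $L\oplus L'\cong L''$, where $L'$ and $L''$ are direct sums of representations as in Step 2. Hence $L$ is good, by Step 1.

Finally, $A:=A(Y,M)$ is an isogeny factor of a power of $J$, whose first cohomology is $H^1(Y,\QQ)\otimes_\QQ M$. We have $H^1_\sigma(A)=V(Y,M\otimes_{K,\sigma}\CC)$. Choosing a basis of $M\otimes_\QQ\CC$ adapted to the decomposition $\oplus_\sigma M\otimes_{K,\sigma}\CC$, we see that each line $\wedge^{top}H^1_\sigma(A)$ is algebraic on that power of $J$, and hence on $A$.
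\end{proof}

\section{The period map near a totally degenerate covering}
\label{sec-period}
In Section \ref{sec-degenerate} we construct an admissible curve with rational components out of five group elements. In Section \ref{sec-rank} we bound the rank of the period map on its deformation space from below. In Section \ref{sec-roots} we specialize to four reflections and one twisted element.

\subsection{An admissible curve associated to five elements}
\label{sec-degenerate}
Let $M$ be a $K$-vector space with a totally positive definite hermitian form $h$. Let $g_0,\dots,g_4$ be non-trivial isometries of $M$, which generate a finite group $G$. Set
\begin{equation}
\label{eq-U}
U:=\Big\{(m_0,\dots,m_4)\in\bigoplus_{j=0}^4\im(g_j-1)\ :\ m_0+\dots+m_4=0\Big\}.
\end{equation}
Let $\mathcal I$ consist of the seven sets
\[
\{0\},\ \{1\},\ \{2\},\ \{3\},\ \{0,1\},\ \{0,1,2\},\ \{0,1,2,3\}.
\]
For $I\in\mathcal I$ put $m_I:=\sum_{j\in I}m_j$, and define the hermitian form
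\begin{equation}
\label{eq-q}
q_I:U\to F,\qquad q_I(m):=h(m_I,m_I).
\end{equation}

Consider the tree with five leaves $0,\dots,4$ and three trivalent vertices $v_1,v_2,v_3$, in which $v_1$ is joined to the leaves $0$ and $1$, $v_2$ to $v_1$ and the leaf $2$, and $v_3$ to $v_2$ and the leaves $3$ and $4$. Orient all edges towards the leaf $4$, and label each edge by the set of leaves behind it. This identifies the set of edges with $\mathcal I$.

Let $C_0$ be the nodal curve of genus $0$ with this dual graph. On each leaf component place the node at $1$, and mark the points $0$ and $\infty$. Then $C_0$ is a stable $10$-pointed curve. We define a $G$-covering of it component by component. Over a trivalent component take the trivial covering $G\times\PP^1$. Let $n_j$ be the order of $g_j$. Over the leaf $j$ take
\[
G\times_{\langle g_j\rangle}\PP^1\to\PP^1,\qquad [g,z]\mapsto z^{n_j},
\]
where $g_j$ acts on the source $\PP^1$ by multiplication by $\exp(2\pi i/n_j)$. Identify the fiber over $1$ with $G$ via $g\mapsto[g,1]$. Glue the coverings over each node by the identity map of $G$.

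The resulting curve $Y_0$ is connected, since the $g_j$ generate $G$. It is an admissible $G$-curve, all its components are rational, and $G$ acts freely on its nodes. Theorem \ref{thm-acv} provides a family over a smooth irreducible $7$-dimensional variety $B$, with local coordinates $t_I$, $I\in\mathcal I$. Let $B^\circ\subset B$ be the locus of smooth fibers. The involution $[g,0]\leftrightarrow[g,\infty]$ extends to the ramification points of the nearby fibers. Hence the action of $G$ on every fiber over $B^\circ$ is paired.

\subsection{Monodromy forms and the rank of the period map}
\label{sec-rank}

\begin{prop}
\label{prop-rank}
Assume that $\dim_KU=2$ and that the seven forms $q_I$ are linearly independent over $\QQ$. Then $\M$ contains an irreducible closed hypersurface, at every point of which all Weil classes are algebraic.
\end{prop}

\begin{proof}
\underline{Step 1:} (Vanishing cycles).
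Let $Y$ be a smooth fiber close to $Y_0$, and set $V:=V(Y,M)$. Let $\delta_I\in H_1(Y,\ZZ)$ be the vanishing cycle of the node $1\in G$ over the edge $I$, oriented according to that edge. The cycles $g\delta_I$, $g\in G$, $I\in\mathcal I$, are all the vanishing cycles. Their span $\Delta\subset H_1(Y,\QQ)$ is Lagrangian, because the components of $Y_0$ are rational.

The linear relations among the vanishing cycles are generated by one relation for each component of $Y_0$, namely the vanishing of the sum of its boundary circles. These are the $G$-translates of
\[
\delta_{\{0,\dots,j\}}=\delta_{\{0,\dots,j-1\}}+\delta_{\{j\}},\qquad 1\leq j\leq3,
\]
and of
\[
(1+g_j+\dots+g_j^{n_j-1})\delta_I=0,\qquad 0\leq j\leq 4,
\]
where in the second line $I$ is the edge at the leaf $j$. The kernel of $1+g_j+\dots+g_j^{n_j-1}$ on $M$ is $\im(g_j-1)$. So $\Hom_G(\Delta,M)$ is identified with $U$, the point $m\in U$ corresponding to the homomorphism $\delta_I\mapsto m_I$. We get an exact sequence
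\[
0\to W\to V\stackrel{\pi}{\to}U\to0,\qquad W:=\Hom_G(H_1(Y,\QQ)/\Delta,M).
\]
The subspace $W$ is isotropic, since $\Delta$ is Lagrangian. We have isomorphisms $H_1(Y,\QQ)/\Delta\cong\Delta^*\cong\Delta$ of $\QQ[G]$-modules, so $\dim_KW=\dim_KU=2$. Thus $(V,\psi)$ is $4$-dimensional and split, and we may identify it with $(V_0,\psi_0)$.

\underline{Step 2:} (The period map).
The monodromy group of $V$ over $B^\circ$ is $K$-linear and preserves $\psi$ and a lattice. The determinants of its elements are algebraic integers of $K$, all of whose conjugates have absolute value $1$, and so they are roots of unity. Hence a subgroup of finite index lies in $\Gamma$. We get a connected finite \'etale covering $B'\to B^\circ$ and a period map
\[
P:B'\to\M,\qquad Y\mapsto A(Y,M),
\]
which is algebraic, by \cite{Bo}.

\underline{Step 3:} (The rank of $P$).
Let $N_I$ be the logarithm of the monodromy of $V$ around $t_I=0$. This monodromy is induced by the Dehn twists along the cycles $g\delta_I$, $g\in G$. By the Picard--Lefschetz formula, $N_I$ factors as $V\to U\to W$, and
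\[
\psi(N_Iv,v)=\pm\sum_{g\in G}\tr_{K/\QQ}\,h\big(v(g\delta_I),v(g\delta_I)\big)
=\pm|G|\,\tr_{K/\QQ}\,q_I(\pi(v)).
\]
A hermitian form $q$ vanishes if $\tr_{K/\QQ}\circ q$ does, since $q(\lambda m)=|\lambda|^2q(m)$ and the elements $|\lambda|^2$, $\lambda\in K$, span $F$ over $\QQ$. Hence the rational endomorphisms $N_I$ are linearly independent over $\QQ$, and so also over $\CC$.

Write $t_I=\exp(2\pi iz_I)$ and choose a splitting $V=U\oplus W$. The subspace $V^{1,0}$ is transversal to $W_\CC$, since $W$ is real and isotropic. It is thus the graph of a linear map $\tau(z):U_\CC\to W_\CC$. The limit mixed Hodge structure at $0\in B$ has only the types $(0,0)$ and $(1,1)$, and its part of weight $0$ is $W$. So the limit Hodge filtration is transversal to $W_\CC$ too. The nilpotent orbit theorem \cite{Sch} now gives
\[
\tau(z)=\pm\sum_{I}z_IN_I+\tau_0(t),
\]
where $\tau_0$ is holomorphic in a neighborhood of $t=0$. Therefore $\partial\tau/\partial z_I$ tends to $\pm N_I$ as $t\to0$. The differential of $P$ thus has rank $7$ at points close to $0$.

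Let $Z$ be the Zariski closure of $P(B')$. It is irreducible of dimension $7$. The Weil classes are algebraic on $P(B')$, by Proposition \ref{prop-paired}. The locus in $\M$ where they are algebraic is a countable union of closed algebraic subsets, and it contains a dense open subset of $Z$. Hence it contains $Z$.
\end{proof}

\subsection{Four reflections and a root of unity}
\label{sec-roots}

\begin{defi}
\label{def-quadruple}
Let $k$ be $\QQ$ or $F$, and let $\zeta$ be a root of unity with $K=k(\zeta)$. Let $R$ be a $2$-dimensional $K$-vector space with a totally positive definite symmetric $k$-bilinear form $(\bullet,\bullet):R\times R\to k$. Assume that multiplication by $\zeta$ is an isometry $w$ of $R$. A \emph{root quadruple} consists of vectors $\alpha_0,\dots,\alpha_3$ with $(\alpha_j,\alpha_j)=2$, which span $R$ over $K$ and satisfy the following conditions.
\begin{enumerate}
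\item
The isometry $w$ and the $k$-linear reflections $r_j$ in the $\alpha_j$ generate a finite group.
\item
For each $j\in\{1,2,3\}$ there is exactly one index $j'<j$ with $(\alpha_{j'},\alpha_j)\neq0$.
\end{enumerate}
\end{defi}

The \emph{relation space} of a root quadruple is the $2$-dimensional space of all $x\in K^4$ with $\sum_jx_j\alpha_j=0$ in $R$. It carries the seven hermitian forms
\begin{equation}
\label{eq-seven}
|x_j|^2\quad(0\leq j\leq3),\qquad b_j:=(\alpha_{j'},\alpha_j)\,\tr(x_j\bar x_{j'})\quad(1\leq j\leq3).
\end{equation}

\begin{cor}
\label{cor-roots}
Suppose that there is a root quadruple for which the forms (\ref{eq-seven}) are linearly independent over $\QQ$. Then $\M$ contains an irreducible closed hypersurface, at every point of which all Weil classes are algebraic.
\end{cor}

\begin{proof}
Let $M:=R\otimes_kK$, with $K$ acting on the second factor, and let $h$ be the hermitian extension of $(\bullet,\bullet)$. The isometries
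\[
g_j:=r_j\otimes1\quad(0\leq j\leq3),\qquad g_4:=w\otimes\zeta^{-1}
\]
generate a finite group. For $j\leq3$ we have $\im(g_j-1)=\alpha_j\otimes K$. The cokernel of $w\otimes1-1\otimes\zeta$ is $R\otimes_KK=R$, since $K=k(\zeta)$. So $\im(g_4-1)$ is the kernel of the multiplication map $R\otimes_kK\to R$. Writing $m_j=\alpha_j\otimes x_j$ for $j\leq 3$, we identify the space (\ref{eq-U}) with the relation space, and
\[
q_I(x)=\sum_{j,l\in I}(\alpha_j,\alpha_l)\,x_j\bar x_l .
\]
Thus $q_{\{j\}}=2|x_j|^2$ and $q_{\{0,\dots,j\}}-q_{\{0,\dots,j-1\}}-q_{\{j\}}=b_j$. So the $q_I$ have the same rational span as the forms (\ref{eq-seven}), and Proposition \ref{prop-rank} applies.
\end{proof}

\section{Hypersurfaces with algebraic Weil classes}
\label{sec-hypersurfaces}

\subsection{The $\GG$-invariant classes}
Over $\CC$ we have $\GG_\CC=SL(V_1)\times SL(V_2)$ and $V_0\otimes_\QQ\CC=V_1\oplus V_1^*\oplus V_2\oplus V_2^*$, where the four summands are the eigenspaces of $K$.

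\begin{lem}
\label{lem-invariants}
Let $A$ be a member of $\Omega$ whose Weil classes are algebraic. Then every $\GG$-invariant class in $H^*(A^n,\QQ)$ is algebraic, for all $n$.
\end{lem}

\begin{proof}
We have $H^*(A^n,\CC)=\wedge^*(V_0\otimes_\QQ\CC^n)$. By the first fundamental theorem of invariant theory for the special linear group \cite[App. F]{FH}, the invariant subalgebra is generated by its elements of degree $2$ and by the subspaces $\wedge^4H^1_\sigma(A)\otimes\Sym^4(\CC^n)$. The rational invariants of degree $2$ are Hodge classes, hence divisor classes. The space $\Sym^4(\CC^n)$ is spanned by the powers $u^4$ with $u\in\ZZ^n$. The line $\wedge^4H^1_\sigma(A)\otimes u^4$ is the pullback of $\wedge^4H^1_\sigma(A)$ by the homomorphism $A^n\to A$ defined by $u$, so it is algebraic.
\end{proof}

\subsection{Mumford--Tate groups and Hecke translates}

\begin{prop}
\label{prop-hypersurface}
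Let $Z\subset\M$ be an irreducible closed hypersurface, at every point of which all Weil classes are algebraic. Then $Z$ has the three properties in Theorem \ref{thm-main}.
\end{prop}

\begin{proof}
(\ref{item-algebraic})
An element $g\in\GG(\QQ)$ defines a $K$-linear quasi-isogeny between the members at $\omega\in\Omega$ and at $g\omega$. So the Weil classes are algebraic along every Hecke translate. The variety $X\times\hat X$ of \cite{M2} is of split type \cite[Lemma 11.1.2]{M2}, and $\kappa(E)$ is of Hodge type on all of $\Omega$ \cite[Theorem 1.1.2]{M2}. Hence $\kappa(E)$ is $\GG$-invariant, and Lemma \ref{lem-invariants} applies to it.

(\ref{item-generic})
Let $\omega$ be a very general point of an irreducible component of $\tilde Z$. Let $H\subset\GG$ be its special Mumford--Tate group, with Lie algebra $\mathfrak h$. The Hodge structures in that component are given by a connected family of homomorphisms $U(1)\to H_\RR$, so they lie in a single $H(\RR)$-orbit.

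Write ${\rm Lie}(\GG_\CC)=\mathfrak g_1\oplus\mathfrak g_2$, with $\mathfrak g_j\cong\mathfrak{sl}_4$, and let $\mathfrak p_j\subset\mathfrak g_j$ be the $4$-dimensional summand of type $(-1,1)$. The tangent space to the orbit is $\mathfrak h^{-1,1}\subset\mathfrak p_1\oplus\mathfrak p_2$, and its dimension is at least $7$. So it projects onto one of the two summands, say $\mathfrak p_1$, and it meets $\mathfrak p_1$ non-trivially. Now $\mathfrak p_1$ and its complex conjugate generate $\mathfrak g_1$. Hence $\mathfrak h_\CC$ projects onto $\mathfrak g_1$, and $\mathfrak h_\CC\cap\mathfrak g_1$ is a non-zero ideal of $\mathfrak g_1$. Thus $\mathfrak g_1\subset\mathfrak h_\CC$. As $\mathfrak h$ is defined over $\QQ$ and the two factors are Galois conjugate, we conclude that $H=\GG$.

The Hodge classes on $A^n$ are therefore the $\GG$-invariant classes, and they are algebraic, by Lemma \ref{lem-invariants}. The invariants in $H^2(A,\CC)$ are spanned by the identity tensors in $V_j\otimes V_j^*$, $j=1,2$, which are fixed by $GL(V_1)\times GL(V_2)$. This group fixes no non-zero Weil class. So no such class is a polynomial in divisor classes.

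(\ref{item-dense})
Write $T\Omega=T_1\oplus T_2$ according to $\Omega=D_1\times D_2$. We claim that $\tilde Z$ has a smooth point $\omega$, whose tangent space contains neither $T_1$ nor $T_2$. Otherwise one of them, say $T_1$, is tangent to $\tilde Z$ along a non-empty open subset. Then $\tilde Z$ contains an open piece of a fiber $D_1\times\{\omega_2\}$, and hence the whole fiber. The projection of $\Gamma$ to the second factor of $\GG(\RR)$ is dense, by strong approximation \cite[Theorem 7.12]{PR}. Since $\tilde Z$ is closed and $\Gamma$-invariant, we get $\tilde Z=\Omega$, a contradiction.

The stabilizer of $\omega$ in $\GG(\RR)$ acts on $T_1$ and $T_2$ by non-isomorphic irreducible representations. So the orbit of a non-zero tangent vector at $\omega$ spans a subspace containing $T_1$ or $T_2$, and is not contained in $T_\omega\tilde Z$.

Let $\tilde S\subset\Omega$ be a local lift of $S$ near a smooth point $s$. By the above, there exists $g\in\GG(\RR)$ with $g\omega=s$, such that $T_s\tilde S$ is not tangent to $g\tilde Z$. So the hypersurface $g\tilde Z$ meets $\tilde S$ transversally at $s$. For all $g'$ close to $g$, the hypersurface $g'\tilde Z$ meets $\tilde S$ at a point close to $s$. We may take $g'\in\GG(\QQ)$, as $\GG(\QQ)$ is dense in $\GG(\RR)$ \cite[Theorem 7.7]{PR}.
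\end{proof}

\section{Examples}
\label{sec-examples}
We now verify the hypothesis of Corollary \ref{cor-roots} for each of the four fields. Together with Proposition \ref{prop-hypersurface}, this proves Theorem \ref{thm-main}.

\subsection{Hermitian forms in two variables}
\label{sec-forms}
In every example $\alpha_2,\alpha_3$ is a $K$-basis of $R$. We use as coordinates on the relation space non-zero rational multiples $y$ of $x_0$ and $z$ of $x_1$. A hermitian form is written uniquely as
\[
[a,b;c]:=a|y|^2+b|z|^2+\tr(cz\bar y),\qquad a,b\in F,\quad c\in K.
\]
For a linear form $\ell=\lambda y+\mu z$ we have
\[
|\ell|^2=[\,|\lambda|^2,|\mu|^2;\mu\bar\lambda\,],\quad
\tr(\ell\bar y)=[\,\tr\lambda,0;\mu\,],\quad
\tr(\ell\bar z)=[\,0,\tr\mu;\bar\lambda\,].
\]
The forms $|x_0|^2$ and $|x_1|^2$ are rational multiples of $[1,0;0]$ and $[0,1;0]$. So it suffices to show that the other five forms have linearly independent images in $(F/\QQ)\oplus(F/\QQ)\oplus K$. By a \emph{relation} we mean below a rational linear relation among these five images.

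\subsection{Two root quadruples in $E_8$}
Here $k=\QQ$, $R=K^2$, $y=x_0$, and $z=x_1$. In both examples $(\alpha_0,\alpha_j)=1$ for $j=1,2,3$, and $\alpha_1,\alpha_2,\alpha_3$ are mutually orthogonal. Thus $b_j=\tr(x_j\bar y)$.

\subsubsection{The field $\QQ(\sqrt2,\sqrt{-1})$}
Let $\zeta:=\exp(2\pi i/8)$. Declare the eight vectors $(\zeta^l,0)$ and $(0,\zeta^l)$, $0\leq l\leq3$, to be an orthonormal basis of $R$. In this basis the roots of $E_8$ are the permutations of $(\pm1,\pm1,0,\dots,0)$ and the vectors $\frac12(\pm1,\dots,\pm1)$ with an even number of minus signs. Multiplication by $\zeta$ is a signed permutation with two sign changes, so it lies in the finite group $W(E_8)$. Set
\[
s:=\frac1{1-\zeta}=\frac{1+\zeta+\zeta^2+\zeta^3}2,\qquad s':=\frac1{1-\zeta^2}=\frac{1+\zeta^2}2,
\]
and consider the roots
\[
\alpha_0=(1,1),\quad\alpha_1=(s,s),\quad\alpha_2=(1-\zeta,0),\quad\alpha_3=(0,1-\zeta^2).
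\]
They have the inner products stated above. On the relation space
\[
-x_2=s(y+sz),\qquad -x_3=s'(y+sz).
\]
Put $\nu:=|s|^2=1+\sqrt2/2$. We have $|s'|^2=1/2$ and $\tr(s)=\tr(s')=1$. Hence
\begin{align*}
b_1&=[0,0;1],\\
-b_2&=[1,0;s^2], & s^2&=\tfrac12(-1+\zeta^2+2\zeta^3),\\
-b_3&=[1,0;ss'], & ss'&=\tfrac12(\zeta^2+\zeta^3),\\
2|x_3|^2&=[1,\nu;s],\\
|x_2|^2&=[\nu,\nu^2;\nu s].
\end{align*}
Only the last form has an irrational first entry, so it does not occur in a relation. The third entries $1$, $s^2$, $ss'$, $s$ of the other four are a $\QQ$-basis of $K$. So there is no non-trivial relation.

\subsubsection{The field $\QQ(\sqrt3,\sqrt{-1})$}
Let $\zeta:=\exp(2\pi i/12)$, so that $\zeta^3=i$ and $\zeta+\zeta^{-1}=\sqrt3$. Define
\[
(u,v):=\tfrac16\,\tr_{K/\QQ}(u_1\bar v_1+u_2\bar v_2)
\]
and
\[
\Lambda:=\{u\in\ZZ[\zeta]^2\ :\ u_2\equiv(1+i)u_1\bmod\sqrt3\}.
\]
For $u\in\Lambda$ write $|u_1|^2+|u_2|^2=a+b\sqrt3$, with $a,b\in\ZZ$. This element is congruent to $3|u_1|^2$ modulo $\sqrt3$. So $3$ divides $a$, and $(u,u)=2a/3$ is even. Thus $\Lambda$ is an even positive definite lattice (it is a model of $E_8$). Its finite isometry group contains $w$ and the reflections in all vectors of $\Lambda$ of square $2$.

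We have $\zeta\equiv-i\bmod\sqrt3$, because $\zeta+\zeta^3=\sqrt3\,\zeta^2$. It follows that $\Lambda$ contains
\[
\alpha_0=(1,1-\zeta),\quad\alpha_1=(\zeta+\zeta^2,-\zeta),\quad
\alpha_2=(\sqrt3\,\zeta^{-1},0),\quad\alpha_3=(0,\sqrt3\,\zeta).
\]
These vectors have square $2$, as $|1\pm\zeta|^2=2\pm\sqrt3$. The values of $u_1\bar v_1+u_2\bar v_2$ on the pairs $(\alpha_1,\alpha_0)$, $(\alpha_2,\alpha_0)$, $(\alpha_3,\alpha_0)$ are $1+\zeta^2$, $1+\zeta^{-2}$, $1+\zeta^2-\sqrt3$, each of trace $6$. On $(\alpha_1,\alpha_2)$, $(\alpha_1,\alpha_3)$, $(\alpha_2,\alpha_3)$ they are $\sqrt3(\zeta^2+i)$, $-\sqrt3$, $0$, each of trace $0$. So the inner products are as stated. On the relation space
\[
-x_2=\frac{\zeta}{\sqrt3}\big(y+(\zeta+\zeta^2)z\big),\qquad
-x_3=\frac{\zeta^{-1}}{\sqrt3}\big((1-\zeta)y-\zeta z\big).
\]
Hence
\begin{align*}
b_1&=[0,\ 0;\ 1],\\
-3b_3&=[3-2\sqrt3,\ 0;\ -\sqrt3],\\
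3|x_3|^2&=[2-\sqrt3,\ 1;\ 1-\tfrac12\sqrt3-\tfrac12i],\\
-3b_2&=[3,\ 0;\ \tfrac12\sqrt3+\tfrac32i+i\sqrt3],\\
3|x_2|^2&=[1,\ 2+\sqrt3;\ \zeta+\zeta^2].
\end{align*}
Only the last form has an irrational second entry. The third entries of the other four have an invertible triangular matrix in the basis $1,\sqrt3,i,i\sqrt3$ of $K$. So there is no non-trivial relation.

\subsection{Two root quadruples in $H_4$}
Here $k=F=\QQ(\sqrt5)$. Put $\varphi:=(1+\sqrt5)/2$, so that $\varphi^2=\varphi+1$, $\varphi^{-1}=\varphi-1$, and $\varphi^{-2}=2-\varphi$. Let $R$ be the Hamilton quaternion algebra over $F$, with basis $1,\qi,\qj,\qk$ and the form $(u,v):=u\bar v+v\bar u$.

The $24$ Hurwitz units and the $96$ quaternions whose coordinates are even permutations of $\frac12(0,\pm1,\pm\varphi^{-1},\pm\varphi)$ form the icosian group \cite[Ch. 8, Sec. 2.1]{CS}. This set is also the root system $H_4$. It is preserved by left multiplication by any of its elements $\alpha$, and by the reflection $u\mapsto-\alpha\bar u\alpha$ in $\alpha$. These maps thus generate a finite group. For both fields we use the icosians
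\[
\alpha_0=\tfrac12(1+\varphi\qj+\varphi^{-1}\qk),\quad
\alpha_1=\tfrac12(\varphi\qi+\qj+\varphi^{-1}\qk),\quad
\alpha_2=1,\quad\alpha_3=\qi .
\]
The non-zero inner products of distinct ones are
\[
(\alpha_0,\alpha_1)=(\alpha_0,\alpha_2)=1,\qquad(\alpha_1,\alpha_3)=\varphi .
\]
Set $x_0=2y$ and $x_1=2z$. Then
\[
b_1=4\,\tr(z\bar y),\qquad b_2=2\,\tr(x_2\bar y),\qquad b_3=2\varphi\,\tr(x_3\bar z).
\]

\subsubsection{The field $\QQ(\sqrt5,\sqrt{-1})$}
Let $\zeta:=i$ act on $R$ by left multiplication by $\qk$. Then $\qk=i\alpha_2$ and $\qj=i\alpha_3$. On the relation space
\[
-x_2=(1+\varphi^{-1}i)y+\varphi^{-1}iz,\qquad -x_3=\varphi iy+(\varphi+i)z .
\]
Hence
\begin{align*}
b_1/4&=[0,\ 0;\ 1],\\
-b_2/2&=[2,\ 0;\ (\varphi-1)i],\\
-b_3/2&=[0,\ 2+2\varphi;\ -(1+\varphi)i],\\
|x_2|^2&=[3-\varphi,\ 2-\varphi;\ 2-\varphi+(\varphi-1)i],\\
|x_3|^2&=[1+\varphi,\ 2+\varphi;\ \varphi-(1+\varphi)i].
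\end{align*}
Consider a relation. The first entries show that the last two forms have equal coefficients. Their sum is $[4,4;2-2i]$. The second entries then show that $b_3$ does not occur. Finally, $1$, $(\varphi-1)i$, and $2-2i$ are linearly independent over $\QQ$. So the relation is trivial.

\subsubsection{The field $\QQ(\sqrt5,\sqrt{-3})$}
Let a primitive cube root of unity $\zeta$ act on $R$ by left multiplication by $\frac12(-1+\qi+\qj+\qk)$, and put $\theta:=1+2\zeta$, so that $\theta^2=-3$. Then
\[
\qj=(1+\zeta)\alpha_2+\zeta\alpha_3,\qquad \qk=\zeta\alpha_2+\bar\zeta\alpha_3 .
\]
On the relation space
\[
-x_2=\theta(\varphi+\bar\zeta)y+(1+\varphi\zeta)z,\qquad
-x_3=-(\varphi+\bar\zeta)y+(\theta-\varphi\zeta)z .
\]
We have $\theta\bar\zeta=1-\zeta$ and $|\varphi+\zeta|^2=|1+\varphi\zeta|^2=2$, as well as
\[
(1+\varphi\zeta)(\varphi+\zeta)=2\zeta,\qquad
(\theta-\varphi\zeta)(\varphi+\zeta)=2(\varphi-1)(1+\zeta).
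\]
Hence
\begin{align*}
b_1/4&=[0,\ 0;\ 1],\\
|x_2|^2&=[6,\ 2;\ 4+2\zeta],\\
-b_2/2&=[3,\ 0;\ 1+\varphi\zeta],\\
|x_3|^2&=[2,\ 4-2\varphi;\ 2(1-\varphi)(1+\zeta)],\\
-b_3&=[0,\ 2+2\varphi;\ -2-2\varphi-2\varphi\zeta].
\end{align*}
Consider a relation. The second entries show that the last two forms have equal coefficients. The third entry of their sum is $2\zeta-4\varphi\zeta-4\varphi$. The elements
\[
1,\qquad 4+2\zeta,\qquad 1+\varphi\zeta,\qquad 2\zeta-4\varphi\zeta-4\varphi
\]
have an invertible triangular matrix in the basis $1,\zeta,\varphi\zeta,\varphi$ of $K$. So the relation is trivial. This completes the proof of Theorem \ref{thm-main}.\qed

\begin{rem}
\label{rem-limit}
The missing eighth parameter cannot be gained by adding reflections. Suppose that $\dim_KR=a$ and that we use $n$ roots spanning $R$ over $K$. The Prym variety then has $d=2(n-a)$, while the covering has $2n+2$ branch points and depends on $2n-1=d+2a-1$ parameters. For $d=4$ and $a=2$ this number is $7$. To dominate $\M$ by this construction one would need $a\geq3$, which $E_8$ and $H_4$ do not allow for a quartic CM-field.
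\end{rem}

\begin{thebibliography}{ADFIO}

\bibitem[ACV]{ACV} D. Abramovich, A. Corti, A. Vistoli, \emph{Twisted bundles and admissible covers}. Comm. Algebra 31 (2003), 3547--3618.

\bibitem[ADFIO]{ADFIO} V. Alexeev, R. Donagi, G. Farkas, E. Izadi, A. Ortega, \emph{The uniformization of the moduli space of principally polarized abelian 6-folds}. J. Reine Angew. Math. 761 (2020), 163--217.

\bibitem[Bo]{Bo} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}. J. Differential Geom. 6 (1972), 543--560.

\bibitem[CS]{CS} J. H. Conway, N. J. A. Sloane, \emph{Sphere packings, lattices and groups}. Third edition, Springer, 1999.

\bibitem[De]{De} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}. Lecture Notes in Math. 349, Springer, 1973, 501--597.

\bibitem[DM]{DM} P. Deligne, \emph{Hodge cycles on abelian varieties} (notes by J. S. Milne). Lecture Notes in Math. 900, Springer, 1982, 9--100.

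\bibitem[FH]{FH} W. Fulton, J. Harris, \emph{Representation theory}. Graduate Texts in Math. 129, Springer, 1991.

\bibitem[vGV]{vGV} B. van Geemen, A. Verra, \emph{Quaternionic Pryms and Hodge classes}. Topology 42 (2003), 35--53.

\bibitem[Ko]{Ko} K. Koike, \emph{Algebraicity of some Weil Hodge classes}. Canad. Math. Bull. 47 (2004), 566--572.

\bibitem[Li]{Li} D. Lieberman, \emph{Numerical and homological equivalence of algebraic cycles on Hodge manifolds}. Amer. J. Math. 90 (1968), 366--374.

\bibitem[M1]{M1} E. Markman, \emph{Cycles on abelian $2n$-folds of Weil type from secant sheaves on abelian $n$-folds}. arXiv:2502.03415.

\bibitem[M2]{M2} E. Markman, \emph{Secant sheaves on abelian $n$-folds with real multiplication and Weil classes on abelian $2n$-folds with complex multiplication}. arXiv:2509.23079.

\bibitem[Mi]{Mi} J. S. Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}. arXiv:2612.32557.

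\bibitem[OAI]{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}. Preprint, 2026, github.com/openai/math.

\bibitem[PZ]{PZ} D. Patel, Y. Zhang, \emph{Algebraicity of Hodge classes on some generalized Prym varieties}. arXiv:2506.13729.

\bibitem[PR]{PR} V. Platonov, A. Rapinchuk, \emph{Algebraic groups and number theory}. Academic Press, 1994.

\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}. Invent. Math. 22 (1973), 211--319.

\bibitem[S1]{S1} C. Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}. Compositio Math. 65 (1988), 3--32.

\bibitem[S2]{S2} C. Schoen, \emph{Addendum to: Hodge classes on self-products of a variety with an automorphism}. Compositio Math. 114 (1998), 329--336.

\bibitem[Se]{Se} J.-P. Serre, \emph{Linear representations of finite groups}. Graduate Texts in Math. 42, Springer, 1977.

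\end{thebibliography}

\end{document}
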